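\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Unique Continuation for Supercritical Potentials]
{On Unique Continuation\\ for Logarithmically Supercritical Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the inequality $|\Delta u|\leq V|u|$ in a domain of $\R^n$, $n\geq3$.
D. Jerison and C. Kenig proved unique continuation for $V\in L^{n/2}$, and
H. Koch and D. Tataru showed that the exponent cannot be lowered. We prove that
the threshold is nevertheless not the scale invariant one: it lies one logarithm
further. If $V\in L^{n/2}(\log L)^{-\gamma}$ with $\gamma<1$, then an $H^1$
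solution which vanishes on a set of positive measure is zero. For $\gamma>1$
there is a nonzero smooth solution which vanishes in a half space. The main tool
is a Carleman inequality with many logarithmic poles, whose loss is almost linear
in $\int V^{n/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a connected open subset of $\R^n$, $n\geq3$, and let $V\geq0$ be
measurable and finite. We study the solutions of
\begin{equation}\label{eq}
|\Delta u|\leq V|u|\quad\text{a.e. in }\Omega,\qquad
u\in H^1_{loc}(\Omega),\quad \Delta u\in L^1_{loc}(\Omega).
\end{equation}
A class of potentials has the unique continuation property (UC) if, for $V$ in
this class, every solution which vanishes on a nonempty open set vanishes in
$\Omega$. This property, and its stronger form for sets of positive measure, are
used to exclude embedded eigenvalues and to prove strict monotonicity of
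eigenvalues, see \cite{JK,FG}.

D. Jerison and C. Kenig \cite{JK} proved (UC), and even strong unique
continuation, for the scale invariant class $L^{n/2}_{loc}$. E. Stein \cite{St}
extended this to potentials which are locally small in weak $L^{n/2}$. Other
scale invariant conditions, all containing some local smallness, were treated by
E. Sawyer \cite{Sa}, S. Chanillo and E. Sawyer \cite{CS}, and D. Kinzebulatov and
L. Shartser \cite{KS}. For gradient terms and variable coefficients see
\cite{Wo,LW,KT1}, and for recent quantitative results see \cite{CET,MZ}.

In the opposite direction, C. Kenig and N. Nadirashvili \cite{KN} disproved (UC)
for $L^1$. H. Koch and D. Tataru \cite{KT2} constructed smooth compactly
supported solutions with $V\in L^s$, for any $s<n/2$. They also have examples
with $V$ in weak $L^{n/2}$, but we know of no such example with $u\in H^1_{loc}$.
These results settle the problem in the Lebesgue scale and lead to the following
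question.

\emph{Does (UC) end at the scale invariant classes? If not, how far beyond
$L^{n/2}$ does it hold?}

We answer it up to powers of $\log\log V$. For $b\in\R$, write $V\in X_b$ if
$$
\int_{\Omega'\cap\{V\geq16\}}V^{n/2}\,\frac{(\log\log V)^b}{\log V}\,dx<\infty
\qquad\text{for all }\Omega'\Subset\Omega .
$$

\begin{Theorem}\label{thm}
Let $u$ satisfy \eqref{eq} with $V\in X_{70}$. If $u$ vanishes on a set of
positive measure, then $u\equiv0$ in $\Omega$.
\end{Theorem}

\begin{Theorem}\label{thm2}
There are $V\in X_{-4n}$ and a real function $u\in C^\infty(\R^n)$,
$u\not\equiv0$, such that $|\Delta u|\leq V|u|$ in $\R^n$ and $u=0$ for
$x_1\geq0$.
\end{Theorem}

In particular, for the Orlicz class defined by
$V^{n/2}\log^{-\gamma}(2+V)\in L^1_{loc}$, (UC) holds when $\gamma<1$ and fails
when $\gamma>1$. The case $\gamma=0$ is that of \cite{JK}.

To state our Carleman inequality we recall the classical one. For $p$ close enough
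to $\frac{2n}{n+2}$ and $\frac1q=\frac1p-\frac2n$,
\begin{equation}\label{JK}
\||x|^mv\|_{q}\leq C\||x|^m\Delta v\|_{p},\qquad
m\in\mathcal M:=\mathbb Z+\tfrac12-\tfrac nq,
\end{equation}
for all $v\in C_0^\infty(\R^n\setminus\{0\})$, with $C$ independent of $m$. This
is due to \cite{JK} for $p=\frac{2n}{n+2}$ and to \cite{St} for nearby $p$; see
also \cite{KL}. (The Kelvin transform exchanges large positive and large negative
$m$.) We fix such a $p=p(n)$ with $1<p<\frac{2n}{n+2}$, and write $B_r=B(0,r)$.

\begin{Proposition}\label{Prop}
Let $\tau\geq\tau_0(n)$, $1\leq N\leq\tau(\log\tau)^{-65}$, and let $V\geq0$
satisfy $\int_{B_1}V^{n/2}dx\leq N$. Then there is a function $\Theta\leq0$ on
$B_1$, depending on $V$ and $\tau$, such that
\begin{equation}\label{Theta}
\frac1{|B_\sigma|}\int_{B_\sigma}|\Theta|\,dx\leq
N(\log\tau)^{65}\log\frac2\sigma,\qquad 0<\sigma\leq1,
\end{equation}
and, for all $u\in W^{2,p}$ with compact support in $B_1$,
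\begin{equation}\label{CI}
\big\|e^{\Theta}|x|^\tau u\big\|_{q}\leq
\big\||x|^\tau\,(|\Delta u|-V|u|)_+\big\|_{p}.
\end{equation}
\end{Proposition}

\begin{Remark}
The usual application of \eqref{JK} absorbs $V$ on balls where its critical norm
is small. A potential in $X_{70}$ need not have any such ball. For example, let
$\{x_j\}$ be dense, $r_j=\exp(-e^j)$ and $V=\sup_j jr_j^{-2}1_{B(x_j,r_j)}$. Then
$V\in X_{70}$, although on no ball is $V$ form bounded or in weak $L^{n/2}$. What
allows us to truncate such a potential is that \eqref{Theta} involves only the
critical norm, regardless of the scales at which $V$ concentrates.
\end{Remark}

Several earlier ideas enter the proof. The truncation follows the pattern of
A. Gonchar's quasianalyticity theorem for rapid rational approximation \cite{Go}.
Weights with many logarithmic poles were used in the plane by H. Donnelly and
C. Fefferman \cite{DF}, and weights adapted to the solution or to the
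coefficients appear in \cite{Wo,KT1}. We use that $\log|x|$ is
$2$-plurisubharmonic in the sense of \cite{HL}, and we compare our weight locally
with limiting Carleman weights from \cite{DKSU}. Our counterexample, like those
of \cite{KN,KT2}, is made of harmonic functions whose poles are smoothed on very
small balls.

Section 2 derives Theorem \ref{thm} from Proposition \ref{Prop}, which is proved
in Section 3. The counterexample is constructed in Section 4.

\section{Proof of Theorem \ref{thm}}

We shall often use the interior estimate
\begin{equation}\label{int}
r^{-2}\|u\|_{L^p(B(x,r))}+r^{-1}\|\nabla u\|_{L^p(B(x,r/2))}
\leq C\big(\|u\|_{L^q(B(x,r))}+\|\Delta u\|_{L^p(B(x,r))}\big).
\end{equation}
In the rest of this section the constants may depend on $u$ and $V$.

Since $V\in L^s_{loc}$ for all $s<n/2$ and $u\in L^{2n/(n-2)}_{loc}$, we have
$\Delta u\in L^{p_1}_{loc}$ for some $p_1>p$. So $u\in W^{2,p}_{loc}$, and the
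inequalities of H\"older and Chebyshev give
\begin{equation}\label{tail}
\|\Delta u\|_{L^p(\Omega'\cap\{V>K\})}\leq C(\Omega')K^{-c},
\qquad K\geq1,\quad\Omega'\Subset\Omega .
\end{equation}
Let $Z=\{u=0\}$. We first show that $u$ is exponentially flat at almost every
point of $Z$.

\begin{Lemma}\label{flat}
For a.e. $x_0\in Z$ there are $c,C>0$ such that, for small $r$,
$$\|u\|_{L^q(B(x_0,r))}+\|\Delta u\|_{L^p(B(x_0,r))}\leq Ce^{-c/r}.$$
\end{Lemma}

\emph{Proof}. Let $V_0(x)=V(x)$ if $V(x)\leq e^{1/|x-x_0|}$, and $V_0(x)=0$
otherwise. By Fubini's theorem,
$$
\int_{\R^n}\int_{\Omega'\cap\{V\geq16\}}V_0^{n/2}\,dx\,dx_0
\leq C\int_{\Omega'\cap\{V\geq16\}}V^{n/2}(\log V)^{-n}dx<\infty .
$$
Hence a.e. $x_0\in Z$ is a density point of $Z$ for which
$V_0\in L^{n/2}_{loc}$. Take such a point as the origin. By \eqref{tail},
\begin{equation}\label{split}
|\Delta u|\leq V_0|u|+f_0,\qquad \|f_0\|_{L^p(B_r)}\leq Ce^{-c/r}.
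\end{equation}

Put $g(r)=\|u\|_{L^q(B_r)}$. As in \cite{FG}, the density condition forces
vanishing of infinite order. Indeed, write $u=v+h$ in $B_{2r}$, where $v$ is the
Newtonian potential of $1_{B_{2r}}\Delta u$ and $h$ is harmonic. Then
$$
\|v\|_q\leq C\|V_0\|_{L^{n/2}(B_{2r})}g(2r)+Ce^{-c/r},\qquad
\sup_{B_r}|h|\leq Cr^{-n/q}(g(2r)+\|v\|_q).
$$
Integrating over $B_r\setminus Z$ gives $g(r)\leq o(1)g(2r)+Ce^{-c/r}$ as
$r\to0$. Thus $g(r)=O(r^k)$ for every $k$.

Let $\chi_0$ be a cut-off function, equal to $1$ near $0$, on whose support $V_0$
has small $L^{n/2}$ norm. By the vanishing just proved, \eqref{split} and
\eqref{int}, we may apply \eqref{JK} to $\chi_0u$ with $m=-t\in\mathcal M$, $t$
large. After absorbing $V_0$ we get
$$
\||x|^{-t}\chi_0u\|_q\leq C^t+C\sum_{j\geq0}2^{(j+1)t}e^{-c2^j}\leq(C_1t)^t .
$$
So $g(r)\leq(C_1tr)^t$. Choosing $t$ within distance $1$ of $(eC_1r)^{-1}$ gives
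the bound for $u$, and \eqref{split} gives the bound for $\Delta u$. \qed

\medskip
\emph{Proof of Theorem \ref{thm}}. Let $x_0$ be as in Lemma \ref{flat}. We claim
that $u=0$ in $B(x_0,r/4)$ whenever $\overline{B(x_0,r)}\subset\Omega$. This
suffices, since the largest open set on which $u=0$ a.e. is then nonempty and
closed in $\Omega$. We may assume that $x_0=0$ and $r=1$.

For large $\tau$ set
$$
\sigma=\tau^{-2},\qquad K=e^{\tau\log^2\tau},\qquad
V_K=V1_{B_1\cap\{V\leq K\}},\qquad N=1+\int V_K^{n/2}dx .
$$
As $V\in X_{70}$, dominated convergence shows that
\begin{equation}\label{N}
N=o\big(\log K\,(\log\log K)^{-70}\big)=o\big(\tau(\log\tau)^{-68}\big).
\end{equation}
Take a standard cut-off function $\chi$, supported in $\{2\sigma<|x|<1\}$ and
equal to $1$ on $\{4\sigma\leq|x|\leq\frac12\}$. Then
$|\Delta(\chi u)|\leq V_K|\chi u|+f$, where
$$f=|2\nabla\chi\cdot\nabla u+u\Delta\chi|+|\chi\Delta u|1_{\{V>K\}}.$$
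Lemma \ref{flat}, \eqref{int} and \eqref{tail} yield
$$
\||x|^{-\tau}f\|_p\leq C2^\tau+C\tau^{2\tau}\big(e^{-c\tau^2}+K^{-c}\big)
\leq C2^\tau .
$$

We apply Proposition \ref{Prop} to the Kelvin transform
$|x|^{2-n}(\chi u)(x^*)$, where $x^*=\sigma x/|x|^2$. It is supported in
$\{\sigma<|x|<\frac12\}$, and its potential $\sigma^2|x|^{-4}V_K(x^*)$ has the
same $L^{n/2}$ norm as $V_K$. On this support all Jacobians and conformal factors
lie between $\tau^{-C}$ and $\tau^C$. In the original variables \eqref{CI}
therefore gives
\begin{equation}\label{upper}
\|e^{\Theta(x^*)}|x|^{-\tau}\chi u\|_q\leq\tau^C2^\tau .
\end{equation}

If the claim is false, then $|u|\geq\delta$ on a set
$E\subset\{\delta<|x|<\frac14\}$ of positive measure, for some $\delta>0$. By
\eqref{Theta} on the ball $B_{\sigma/\delta}$, and by \eqref{N},
$$\int_E|\Theta(x^*)|\,dx\leq C(\delta)N(\log\tau)^{66}=o(\tau).$$
Jensen's inequality on $E$ now bounds the left side of \eqref{upper} from below
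by $4^\tau e^{-o(\tau)}$. This is a contradiction for large $\tau$. \qed

\section{Proof of the Carleman Inequality}

In this section $c$, $C$ and the bounds in $O(1)$ depend only on $n$, and $\tau$
is large. We extend $u$ and $V$ by zero, and put $f=(|\Delta u|-V|u|)_+$ and
$$
\Lambda=\log\tau,\qquad A=\Lambda^5,\qquad T=A^4,\qquad R=A^6,\qquad
D=R^2\Lambda=\Lambda^{61}.
$$
A function is called \emph{$2$-convex with constant $\lambda$} if the trace of
its Hessian on every two-dimensional subspace is at least $\lambda$. We use the
functions
$$
k_s(y)=\frac12\log\frac{s^2+|y|^2}{s^2+25},\qquad
L(\alpha,z)=\frac12\log\big(1+2\alpha\cdot z+|\alpha|^2|z|^2\big).
$$
For $|y|\leq5$ we have $k_0\leq k_s\leq0$. As a function of $\log|y|$, $k_s$ is
convex with slope in $[0,1]$. Its Hessian is
$(s^2+|y|^2)^{-1}I-2(s^2+|y|^2)^{-2}y\otimes y$, so
\begin{equation}\label{2conv}
k_s\text{ is $2$-convex at $y$ with constant }\frac{2s^2}{(s^2+|y|^2)^2}.
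\end{equation}
For $\alpha\neq0$, $L(\alpha,\cdot)$ is, up to a constant, the logarithm of the
distance to $-\alpha/|\alpha|^2$.

\medskip
{\bf Step 1. Construction of the weight.}
Let $\varepsilon_0=\varepsilon_0(n)$ be small; it is fixed in Lemma \ref{max}.
The $\varepsilon$-net theorem (\cite{HW}, \cite[Chapter 10]{Ma}) says that, given
a probability measure and a family of sets of finite Vapnik--Chervonenkis
dimension, some set of $O(\varepsilon^{-1}\log(2/\varepsilon))$ points meets all
members of measure at least $\varepsilon$. The annuli $\{s_1<|y-a|<s_2\}$,
$a\in\R^n$, $s_1\geq0$, form such a family, since each is given by two quadratic
inequalities. Applying the theorem to the normalized measure $V^{n/2}dx$, we find
$P\subset\overline{B_1}$ with $\#P\leq CN\Lambda$ such that
\begin{equation}\label{net}
\|V\|_{L^{n/2}(G)}\leq\varepsilon_0
\quad\text{for every open ball or annulus $G$ disjoint from $P$.}
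\end{equation}
We add to $P$ the origin and a unit vector, and write $\varrho(x)=\dist(x,P)$.

Let $\nu=\sum_{a\in P}\nu_a\delta_a$, where $\nu_0=\tau/D$ and $\nu_a=1$ for
$a\neq0$. With $\nu(a,s)=\nu(\overline{B(a,s)})$, define
$$
w(a,s)=1-\frac{\nu(a,\tau^{-9}s)}{\nu(a,\tau^9s)},\qquad
\phi_a=D\nu_a\Big(k_0+\int_0^\infty w(a,s)k_s\frac{ds}s\Big),
$$
and $\phi(x)=\sum_{a\in P}\phi_a(x-a)$. Since $1-t\leq-\log t$,
\begin{equation}\label{w}
\int_0^\infty w(a,s)\frac{ds}s\leq18\Lambda\log\frac{\nu(P)}{\nu_a}
\leq C\Lambda^2 .
\end{equation}
For $a=0$ we use also $\nu_0\log(\nu(P)/\nu_0)\leq\#P$. It follows that the
coefficients of all terms of $\phi$ other than $\tau k_0(x)$ have total mass at
most
\begin{equation}\label{mass}
CD\Lambda^2\#P\leq CN\Lambda^{64}\leq\tau .
\end{equation}

For a nonempty proper subset $S\subset P$, choose $a_S\in S$ and put
$$r_S=\tau^2\diam S,\qquad R_S=\tau^{-2}\dist(S,P\setminus S).$$
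We call $S$ a \emph{cluster} if $R_S\geq4r_S$. Two clusters are nested or
disjoint, so there are at most $2\#P$ of them. For a cluster $S$ let
$$
G_S=\{r_S<|y-a_S|<R_S\},\qquad G_S^*=\{r_S/2<|y-a_S|<2R_S\}.
$$
If $y\in G^*_S$, then $\varrho(y)$ is comparable to $|y-a_S|$ and
$S=P\cap B(y,2\varrho(y))$. Hence the sets $G_S^*$ are disjoint from each other
and from $P$. A point $x\notin P$ is called \emph{radial} if
$2r_S\leq|x-a_S|\leq R_S/2$ for some cluster $S$. No point of
$\partial G_S\setminus P$ is radial.

On $G_S^*$, by \eqref{mass}, moving all poles of $S$ to $a_S$ changes $\phi$ by
$O(1)$, and the other poles contribute a constant plus $O(1)$. Thus
\begin{equation}\label{rad}
\phi(y)=h_S(\log|y-a_S|)+O(1)\qquad\text{in }G_S^*,
\end{equation}
where $h_S$ is convex with slope in $[D\nu(S),2\tau]$. Let $m_S$ be the slope of
its chord over $[\log r_S,\log R_S]$. If $S$ is a single point, let
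$m_S=D\nu(S)$. Choose $\theta_S\in[0,1)$ with $m_S+\theta_S\in\mathcal M$. Our
weight is
$$
\Phi=\phi+\omega,\qquad
\omega(y)=\sum_S\theta_S\log\min\Big\{1,\frac{\max\{r_S,|y-a_S|\}}{R_S}\Big\},
$$
the sum being over all clusters. Since the $G_S$ are disjoint,
\begin{equation}\label{Lip}
|\nabla\omega|\leq C/\varrho,\qquad|\nabla\Phi|\leq C\tau/\varrho,\qquad
\Phi\leq\tau k_0\ \text{ in }B_4 .
\end{equation}

\medskip
{\bf Step 2. A maximum principle.}
For $x\notin P$ put
$$U_x=B(x,\tau^{-3}\varrho(x)),\qquad \Psi(x)=\log\|u\|_{L^q(U_x)}.$$
The function $e^\Psi$ is continuous outside $P$.

\begin{Lemma}\label{max}
Let $n\leq m\leq4\tau$, and let $G$ and $\ell$ be of one of the following types.

(a) $G=B(x_1,\rho)$ with $\varrho(x_1)/\tau\leq\rho\leq\varrho(x_1)/4$, and
$$\ell(x_1+\rho\zeta)=m\big(L(\alpha,\zeta)-L(\beta,\zeta)\big)+const,
\qquad\alpha\neq\beta,\quad|\alpha|,|\beta|\leq\tfrac1{10}.$$

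(b) $G=G_S$ and $\ell(y)=m\log|y-a_S|+const$, with $m\in\mathcal M$.

Let $\Gamma=\partial G\setminus P$ and $G^+=G\cup\bigcup_{y\in\Gamma}U_y$. If
$U_x\subset G$, then
$$
e^{\Psi(x)+\ell(x)}\leq\tau^C\Big(\max_\Gamma e^{\Psi+\ell}
+\|e^\ell f\|_{L^p(G^+)}\Big).
$$
\end{Lemma}

\emph{Proof}. We first check that
\begin{equation}\label{loc}
\|e^\ell v\|_q\leq C\|e^\ell\Delta v\|_p
\end{equation}
for $v\in W^{2,p}$ supported in $\overline{G^+}$. In case (b) this is \eqref{JK}.
Here $v$ need not vanish near $a_S$, because $m>2$ and so the error from a
cut-off at $a_S$ tends to zero.

In case (a) we rescale to the variable $\zeta\in B_2$ and use the M\"obius map
$$
\zeta'=\frac{\zeta+|\zeta|^2\beta}{1+2\beta\cdot\zeta+|\beta|^2|\zeta|^2},
\qquad\text{that is,}\qquad
\frac{\zeta'}{|\zeta'|^2}=\frac{\zeta}{|\zeta|^2}+\beta .
$$
Since $e^{L(\alpha,\zeta)}=|\zeta|\,\big|\alpha+\zeta/|\zeta|^2\big|$, we have
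$L(\alpha,\zeta)-L(\beta,\zeta)=L(\alpha-\beta,\zeta')$. This function is bounded
on $B_2$, so $m$ may be replaced by a nearest point of $\mathcal M$. The
conformal factor of the map is bounded above and below on $B_2$. Hence
\eqref{JK}, applied to the corresponding Kelvin transform of $v$, gives
\eqref{loc}.

On each sphere in $\Gamma$ the function $\varrho$ is comparable to a constant.
Take a cut-off function $\chi$ with $\chi=1$ on $G$ and
$|\nabla^j\chi|\leq C(\tau^{-3}\varrho)^{-j}$, $j=1,2$, whose support outside $G$
and $P$ is covered by at most $\tau^C$ balls $B(y,\frac12\tau^{-3}\varrho(y))$,
$y\in\Gamma$. Apply \eqref{loc} to $\chi u$. By \eqref{net} the term $V|\chi u|$
is absorbed if $\varepsilon_0$ is small. Since $|\nabla\ell|\leq C\tau^2/\varrho$,
the function $\ell$ varies by $O(1)$ on $U_x$ and on each $U_y$. Finally, by
\eqref{int} and \eqref{net}, the $L^p$ norm of
$2\nabla\chi\cdot\nabla u+u\Delta\chi$ on a ball of the covering is at most
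$C(e^{\Psi(y)}+\|f\|_{L^p(U_y)})$. Summation proves the lemma. \qed

\medskip
{\bf Step 3. The weight near a point which is not radial.}
There the weight is one logarithm, which may be very strong, plus a remainder
which is controlled by the constant of $2$-convexity.

\begin{Lemma}\label{str}
Let $x\in B_2\setminus P$ be not radial, and let $r=\varrho(x)$. There is
$\delta\in[r/\tau,r/(4R)]$ such that, for $|z|\leq R$,
$$
\Phi(x+\delta z)=\psi(z)+O(1),\qquad\psi(z)=mL(\alpha,z)+\psi_1(z).
$$
Here $\psi$ is $2$-convex with constant $4$, $D\leq m\leq2\tau$,
$|\alpha|\leq1/(4R)$, and
\begin{equation}\label{psi1}
|\nabla\psi_1|^2\leq Am,\qquad|\nabla^2\psi_1|\leq A,\qquad
|\nabla^3\psi_1|\leq A/R .
\end{equation}
\end{Lemma}

\emph{Proof}. Put
$$
P'=P\cap B(x,\tau^3r),\qquad\mu=\nu(x,2\tau^3r),\qquad
\eta=2\tau^{-6}r,\qquad d_a=|x-a|.
$$
We have $\diam P'\geq\tau^{-3}r$. Otherwise $P'$ would be a cluster with
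$r_{P'}<r/\tau$ and $R_{P'}\geq\tau r/2$, and $x$ would be radial. The definition
of $w$ gives
\begin{equation}\label{wlow}
w(a,s)\geq1-\nu(a,\eta)/\mu,\qquad a\in P',\quad d_a\leq s\leq2d_a .
\end{equation}

If some $a_*\in P'$ has $\nu(a_*,\eta)>\mu/2$, let
$H=P\cap\overline{B(a_*,2\eta)}$. If not, let $H=\emptyset$. Two balls which each
carry more than half of $\mu$ must meet, so
\begin{equation}\label{light}
\nu(a,\eta)\leq\mu/2\qquad\text{for }a\in P'\setminus H .
\end{equation}
Define
$$
\lambda_a=D\nu_a\int_0^\infty\frac{w(a,s)\,s\,ds}{(s^2+d_a^2)^2}
\leq\frac{D\nu_a}{d_a^2},\qquad\lambda=\sum_{a\in P'\cup H}\lambda_a .
$$
We claim that
\begin{equation}\label{lam}
cD\leq\lambda r^2\leq2\tau .
\end{equation}
The upper bound is clear. For the lower bound let $a_0\in P$ be nearest to $x$.
If $\nu(a_0,\eta)\leq\mu/2$, then $\lambda_{a_0}\geq cD/r^2$ by \eqref{wlow}.
Otherwise consider the points $a\in P\cap\overline{B(a_0,\eta)}$. Each has
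$\nu(a,\eta)\leq\mu-1$, because $\diam P'>2\eta$. So
$\lambda_a\geq cD\nu_a/(\mu r^2)$ by \eqref{wlow}. Their total $\nu$-mass exceeds
$\mu/2$, and \eqref{lam} follows.

For $y\in B(x,r/2)$ let
$$
\tilde\psi(y)=\sum_{a\in P'\setminus H}\phi_a(y-a)+\sum_{a\in H}\phi_a(y-a_*).
$$
By \eqref{mass} and \eqref{Lip}, $\Phi-\tilde\psi$ is a constant plus $O(1)$ in
this ball. By \eqref{2conv}, $\tilde\psi$ is $2$-convex there with constant
$c_0\lambda$, for some $c_0=c_0(n)>0$.

For $a\in P'\setminus H$ put $g_a(y)=\phi_a(y-a)$. For $a\in H$ put
$$
g_a(y)=\phi_a(y-a_*)-m_a\log|y-a_*|,\qquad
m_a=D\nu_a\Big(1+\int_0^{d_a}w(a,s)\frac{ds}s\Big).
$$
In both cases
\begin{equation}\label{ga}
|\nabla^jg_a|\leq C\Lambda^2\lambda_ad_a^{2-j}\quad\text{in }B(x,r/2),
\qquad j=1,2,3 .
\end{equation}
In the first case this follows from \eqref{w}, since \eqref{wlow} and
\eqref{light} give $\lambda_a\geq cD\nu_a/d_a^2$. In the second case, at distance
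comparable to $d_a$ from the pole, the $j$-th derivatives of $k_s-k_0$ for
$s\leq d_a$, and of $k_s$ for $s\geq d_a$, are bounded by
$Cd_a^{2-j}s^2(s^2+d_a^2)^{-2}$. Integration in $s$ gives \eqref{ga}.

By \eqref{ga} and the Cauchy--Schwarz inequality, $g=\sum g_a$ satisfies
$$
|\nabla g|^2\leq C\Lambda^4\lambda D\mu,\qquad
|\nabla^2g|\leq C\Lambda^2\lambda,\qquad|\nabla^3g|\leq C\Lambda^2\lambda/r .
$$
Take $\delta^2=4/(c_0\lambda)$, which lies in the stated range by \eqref{lam},
and $\psi(z)=\tilde\psi(x+\delta z)+const$. If $H\neq\emptyset$, let
$m=\sum_Hm_a$ and $\alpha=\delta(x-a_*)/|x-a_*|^2$. If $H=\emptyset$, let
$m=D\mu$ and $\alpha=0$. In both cases $m\geq D\mu/2$ and
$\psi_1(z)=g(x+\delta z)+const$. This gives \eqref{psi1}. \qed

\medskip
{\bf Step 4. Estimate of the supremum.}
Let
$$F=\Psi+\Phi,\qquad M=\sup F,\qquad E=\log\|e^{\tau k_0}f\|_p .$$
Since $F=-\infty$ outside $B_2$, we have $M<\infty$. We claim that
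\begin{equation}\label{claim}
M\leq E+\Lambda^{41}.
\end{equation}
Suppose that this is false.

\smallskip
\emph{Passing to a point which is not radial.}
Take $x$ with $F(x)>M-1$, and suppose that it is radial, with cluster $S$. By
\eqref{rad} and the convexity of $h_S$, there is
$\ell=(m_S+\theta_S)\log|y-a_S|+const$ such that $\Phi\leq\ell+C$ in $G_S$ and
$|\Phi-\ell|\leq C$ on $\Gamma$.

Moreover $\ell\leq\tau k_0+C$ in $G_S^+$. Indeed, this holds on $\Gamma$ by
\eqref{Lip}. Up to $O(1)$, the difference $\ell-\tau k_0$ is an affine function
of $\log|y-a_S|$, and it is nondecreasing if $S$ is a single point.

Lemma \ref{max}(b) now gives $e^{M}\leq\tau^C(\max_\Gamma e^F+e^E)$, so
$\max_\Gamma F\geq M-C\Lambda$. Thus in all cases there is a point $x$ which is
not radial and has $F(x)>M-\Lambda^2$. Apply Lemma \ref{str} at this point, and
write $\Psi(z)$ for $\Psi(x+\delta z)$. Then
\begin{equation}\label{near}
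(\Psi+\psi)(z)\leq(\Psi+\psi)(0)+2\Lambda^2,\qquad|z|\leq R .
\end{equation}

\smallskip
\emph{Avoiding critical points.}
We find a function $\psi^*$, $2$-convex with constant $2$, and a point $z_0$ with
$|z_0|\leq7T$, such that
\begin{equation}\label{z0}
|\nabla\psi^*(z_0)|\geq T,\qquad
\Psi+\psi^*\leq(\Psi+\psi^*)(z_0)+2\Lambda^2\quad\text{for }|z|\leq R .
\end{equation}
If $|\nabla\psi(0)|\geq T$, take $\psi^*=\psi$ and $z_0=0$.

Otherwise we tilt the weight, as one does for test functions with vanishing
gradient in the theory of viscosity solutions (compare \cite{BG}). In this case
\eqref{psi1} gives $m|\alpha|\leq2(Am)^{1/2}$. Hence $|\nabla^2\psi|\leq CA$ and
$|\nabla^3\psi|\leq CA/R$. Let $\xi$ be a unit eigenvector of $\nabla^2\psi(0)$
for its largest eigenvalue $\kappa\in[2,CA]$, and put
$$\psi^*(z)=\psi(z)+3T\xi\cdot z-\tfrac12|z|^2 .$$
Let $z_0$ maximize $\Psi+\psi^*$ on $\{|z|\leq R\}$. By \eqref{near},
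$3T\xi\cdot z_0-\frac12|z_0|^2\geq-2\Lambda^2$. So $|z_0|\leq7T$ and
$\xi\cdot z_0\geq-\Lambda^2/T$. Consequently
$$
\xi\cdot\nabla\psi^*(z_0)\geq2T+(\kappa-1)\,\xi\cdot z_0-CAT^2/R\geq T,
$$
which proves \eqref{z0}.

Put $x_1=x+\delta z_0$. In both cases
\begin{equation}\label{tilt}
|\psi^*-\psi|\leq CT^2\quad\text{for }|z|\leq8T,\qquad F(x_1)\geq M-CT^2 .
\end{equation}

\smallskip
\emph{Comparison with a weight with two poles.}
Moving the origin to $z_0$, we can write
$\psi^*(z_0+z)=mL(\alpha_0,z)+\psi_2(z)$, where $|\alpha_0|\leq1/R$ and, for
$|z|\leq2A$,
$$
|\nabla\psi_2(0)|\leq2(Am)^{1/2},\qquad|\nabla^2\psi_2|\leq CA,\qquad
|\nabla^3\psi_2|\leq A/R .
$$
Put $\beta_0=-\nabla\psi_2(0)/m$. Then $m|\beta_0|^2\leq4A$,
$|\beta_0|\leq A^{-5}$, and
$$Y:=\nabla\psi^*(z_0)=m(\alpha_0-\beta_0).$$
For $v\in\R^n$ let
$$\ell_v(z)=m\big(L(\alpha_0+v,z)-L(\beta_0+v,z)\big).$$
At $z=0$ the function $L(\alpha,\cdot)$ has gradient $\alpha$ and Hessian
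$|\alpha|^2I-2\alpha\otimes\alpha$. Therefore
$$
\nabla\ell_v(0)=Y,\qquad\nabla^2\ell_v(0)=\mathcal B(\alpha_0+\beta_0+2v),
$$
where $\mathcal B(v)=(Y\cdot v)I-Y\otimes v-v\otimes Y$. Let $e=Y/|Y|$. The
matrix $\mathcal B(v)$ has trace zero on each plane containing $e$, and
$\mathcal B(v)e=-|Y|v$.

Consider
$$
Q=\nabla^2\psi^*(z_0)-\nabla^2\ell_0(0)
=\nabla^2\psi_2(0)+m\nabla_z^2L(\beta_0,0).
$$
Its norm is at most $CA$, and its trace on each plane containing $e$ is at least
$2$. Choose
$$v=-\frac{Qe-e}{2|Y|},\qquad\text{so that}\qquad
|Y||v|\leq CA,\quad|v|\leq CA^{-3}.$$
Then $Q'=Q-2\mathcal B(v)$ satisfies $Q'e=e$, and its trace on each plane
containing $e$ is still at least $2$. Hence $Q'\geq I$.

The matrix $Q'$ is the Hessian at $0$ of
$$
\psi^*(z_0+z)-\ell_v(z)=\psi_2(z)+mL(\beta_0,z)-(\ell_v-\ell_0)(z).
$$
We bound the third derivatives of this function for $|z|\leq2A$. Each term in the
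Taylor series of $L(\alpha,z)$ has the same degree in $\alpha$ as in $z$. So, when
$|\alpha||z|$ is small, $|\nabla_z^3L|\leq C|\alpha|^3$ and
$|\nabla_\alpha^2\nabla_z^3L|\leq C|\alpha|$. The function $\ell_v-\ell_0$ is a
second difference of $mL$ in the parameter, with increments $\alpha_0-\beta_0$ and
$v$. The third derivatives are thus at most
$$A/R+Cm|\beta_0|^3+C|Y||v|A^{-3}\leq CA^{-2}.$$
So the Hessian stays above $\frac12I$, and
\begin{equation}\label{touch}
\psi^*(z_0+z)-\psi^*(z_0)\geq\ell_v(z)+\tfrac14|z|^2,\qquad|z|\leq2A .
\end{equation}

Apply Lemma \ref{max}(a) at $x_1$, with $\rho=A\delta$ and
$\ell(x_1+\delta z)=\ell_v(z)+\Phi(x_1)$. Its hypotheses hold because
$L(\alpha,A\zeta)=L(A\alpha,\zeta)$. By \eqref{touch}, \eqref{tilt} and
\eqref{Lip}, we have $\ell\leq\tau k_0+CT^2$ in $G^+$. Since $T^2=\Lambda^{40}$
and \eqref{claim} fails, \eqref{tilt} shows that the term containing $f$ is less
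than half of the left side. Hence there is $z$ with $|z|=A$ and
$$\Psi(z_0+z)+\ell_v(z)\geq\Psi(z_0)-C\Lambda .$$
Together with \eqref{touch} this gives
$$(\Psi+\psi^*)(z_0+z)\geq(\Psi+\psi^*)(z_0)+\tfrac14A^2-C\Lambda,$$
which contradicts \eqref{z0}. So \eqref{claim} is proved.

\medskip
{\bf Step 5. End of the proof of Proposition \ref{Prop}.}
By \eqref{Lip}, $\Phi$ varies by $O(1)$ on each $U_x$. Fubini's theorem gives
$$
\int\varrho^qe^{q\Phi}|u|^qdy\leq C\tau^{3n}\int_{B_2}\varrho^{q-n}e^{qF}dx
\leq C\tau^{3n}\#P\,e^{qM}.
$$
By \eqref{claim}, inequality \eqref{CI} therefore holds with
$$\Theta=\Phi-\tau k_0+\log(\varrho/5)-2\Lambda^{41}.$$
Recall that $k_0\leq k_s\leq0$, and note that the term of $\omega$ belonging to
$S$ is at least $k_0(\cdot-a_S)$. So \eqref{mass} gives numbers $M_a\geq0$ such
that, in $B_1$,
$$
0\geq\Theta(x)\geq\sum_{a\in P}M_ak_0(x-a)-2\Lambda^{41},\qquad
\sum_{a\in P}M_a\leq CN\Lambda^{64}.
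$$
The mean of $|k_0(x-a)|$ over $B_\sigma$ is at most $C\log(2/\sigma)$, and
\eqref{Theta} follows. \qed

\section{Proof of Theorem \ref{thm2}}

The notation of Section 3 is no longer in force. We write
$x=(t,z,y)\in\R\times\R^{n-2}\times\R$ and $x'=(t,z)$. The following lemma passes
from the constant $1$ to the constant $e^{-S}$, using $O(S)$ poles in each cube
of side $S$.

\begin{Lemma}\label{block}
For large $S$ let $\mathcal E_S$ be the union of the balls of radius $e^{-S}$
with centers $(0,Sl,(j+\frac12)\pi)$, $l\in\mathbb Z^{n-2}$, $j\in\mathbb Z$.
There is a real $U_S\in C^\infty(\R^n)$ such that $U_S=1$ for $t\leq-2C_*S$,
$U_S=e^{-S}$ for $t\geq2C_*S$, and
\begin{equation}\label{US}
|\Delta U_S|\leq\big(e^{-S}+Ce^{2S}1_{\mathcal E_S}\big)|U_S|,\qquad
|\nabla^iU_S|\leq e^{C(i)S}\quad(i\geq0).
\end{equation}
The constants do not depend on $S$.
\end{Lemma}

\emph{Proof}. Let $g$ be the Dirichlet Green function of the slab $\{0<y<\pi\}$
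with pole $(0,0,\pi/2)$, extended to $\R^n$ by odd reflections. It has the sign of
$\sin y$. Let $Y$ be the positive decaying radial solution of $\Delta Y=Y$ in
$\R^{n-1}\setminus\{0\}$. By Hopf's lemma and the maximum principle, $|g|$ is
comparable to $Y(x')|\sin y|$ for $|x'|\geq1$. Hence
\begin{equation}\label{green}
|g|\geq ce^{-2|x'|}|\sin y|\ \text{ everywhere},\qquad
|\nabla^ig|\leq C(i)e^{-|x'|}\ \text{ for }|x'|\geq2 .
\end{equation}

Near a pole $a$, the function $\pm g$ is $c_n|x-a|^{2-n}$ plus a harmonic
function. Replace $|x-a|^{2-n}$ by $\rho^{2-n}\Gamma((x-a)/\rho)$, where
$\rho=e^{-S}$ and $\Gamma$ is a fixed smooth positive function equal to
$|x|^{2-n}$ for $|x|\geq1$. The resulting smooth function $g_S$ still has the sign
of $\sin y$ and satisfies \eqref{green}. Put
$$h(t,z,y)=\sum_{l\in\mathbb Z^{n-2}}g_S(t,z-Sl,y).$$
All terms have the same sign. So $h$ is harmonic outside $\mathcal E_S$, and
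\begin{equation}\label{h}
\begin{split}
&|h|\geq c\rho^{2-n},\quad|\Delta h|\leq C\rho^{-n}\quad\text{in }\mathcal E_S,\\
&|\nabla^ih|\leq C(i)e^{-|t|/2}\quad\text{for }|t|\geq S,\\
&|h|\geq e^{-C_0S}|\sin y|\quad\text{for }S\leq t\leq2S .
\end{split}
\end{equation}
In the layer $S\leq t\leq2S$, the last two bounds give
$|\partial_yh|\geq\frac12e^{-C_0S}$ within distance $\frac12e^{-C_0S}$ of the
planes $\sin y=0$, and $|h|\geq ce^{-2C_0S}$ elsewhere. Thus
$$|h|+|\nabla h|\geq\eta:=e^{-3C_0S}\qquad\text{for }S\leq t\leq2S .$$

Let $\kappa=\eta^{-6}e^{2S}$, and fix $C_*>2$ so that
$\kappa e^{-C_*S/2}\leq e^{-4S}$. Choose smooth functions $\chi(t)$ and $\zeta(t)$
with derivatives bounded independently of $S$, as follows. The function $\chi$
decreases from the value $1$ for $t\leq S$ to the value $e^{-S}$ for $t\geq2S$.
The function $\zeta$ takes values in $[0,1]$, equals $1$ for $|t|\leq C_*S$ and
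vanishes for $|t|\geq2C_*S$.

The Laplacian of $\chi+\kappa\zeta h$ need not vanish on its zero set, so we add a
correction. Define
$$
W=\zeta h+\frac\chi\kappa,\qquad
\beta=-\frac{\chi''}{2|\nabla W|^2+W^2},\qquad U_S=\kappa W+\beta W^2,
$$
with $\beta=0$ outside the layer. In the layer the denominator is at least
$c\eta^2$. So $\beta$ is smooth and $|\nabla^i\beta|\leq C(i)\eta^{-2-2i}$. There
$\kappa\Delta W=\chi''$, and therefore
$$
\Delta U_S=W\big(-\beta W+2\beta\Delta W+4\nabla\beta\cdot\nabla W
+W\Delta\beta\big).
$$
This gives $|\Delta U_S|\leq C\eta^{-6}|W|$, while $|U_S|\geq\kappa|W|/2$. So the
first inequality in \eqref{US} holds in the layer.

In $\mathcal E_S$ it follows from the first line of \eqref{h}. For
$C_*S\leq|t|\leq2C_*S$ we have $|\Delta U_S|\leq Ce^{-4S}$ and
$U_S\geq e^{-S}/2$. Everywhere else $U_S$ is harmonic. The bounds for the
derivatives are clear from the construction. \qed

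\medskip
\emph{Proof of Theorem \ref{thm2}}. For $k\geq k_0$, with $k_0$ large, put
$$
S_k=e^{\sqrt k},\qquad m_k=k^2S_k,\qquad
c_k=\exp\Big(-\sum_{k_0\leq j<k}S_j\Big).
$$
Let $I_k$ be consecutive intervals of length $6C_*k^{-2}$, with midpoints $t_k$,
which accumulate at $0$ from the left. Define
$$u(t,z,y)=c_kU_{S_k}\big(m_k(t-t_k),m_kz,m_ky\big),\qquad t\in I_k,$$
with $u=1$ to the left of $I_{k_0}$ and $u=0$ for $t\geq0$. Near the two ends of
$I_k$ the function equals $c_k$ and $c_{k+1}$. Since $S_k^{-1}\sum_{j<k}S_j$ tends
to infinity, \eqref{US} shows that all derivatives of $u$ tend to zero uniformly
as $t\to0$. So $u\in C^\infty(\R^n)$.

The numbers $m_k^2e^{-S_k}$ are bounded. Hence $|\Delta u|\leq V|u|$, where
$V=Cm_k^2e^{2S_k}$ on the balls of radius $e^{-S_k}/m_k$ which come from
$\mathcal E_{S_k}$, and $V=C$ elsewhere. On each of these balls
$\int V^{n/2}dx\leq C$ and $\log V\geq S_k$. A fixed bounded set meets at most
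$Cm_kk^{2(n-2)}=Ck^{2n-2}S_k$ of them. So the integral which defines $X_{-4n}$ is
at most
$$C+C\sum_kk^{2n-2}S_k\cdot\frac{(\sqrt k)^{-4n}}{S_k}<\infty . \qed$$

\section{Conclusion}

Both theorems come from the same count. Truncating $V$ at the height $e^\tau$
makes an error of size $e^{-c\tau}$, and leaves a potential of critical mass
$$N(\tau)=\int_{\{V\leq e^\tau\}}V^{n/2}dx .$$
Up to logarithmic factors, Proposition \ref{Prop} shows that this potential costs
only $e^{N(\tau)}$, and Lemma \ref{block} shows that a mass $N$ can indeed reduce
a solution by the factor $e^{-N}$. The threshold is therefore
$N(\tau)\approx\tau$, which is the class $L^{n/2}(\log L)^{-1}$.

The exponents $70$ and $-4n$ have not been optimized. Our theorems say nothing
about the classes $X_b$ between them, and in particular about the endpoint
$\gamma=1$. To treat that case by this method one would have to remove the powers
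of $\log\tau$ which are lost in Sections 2 and 3.

\end{document}
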